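# Springer Theory for Arbitrary Representations Using Nearby Cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\,|\,V$ be a rational representation of a connected complex reductive group. Shrinking a closed orbit, or a general fiber of the quotient map, to its asymptotic cone produces a perverse sheaf of nearby cycles. For a general adjoint orbit this is the Springer sheaf. Grinberg extended Springer theory in this form to visible polar representations.

We remove all hypotheses on the representation. The Fourier transform of the nearby cycles is always an intersection homology sheaf, over any field of coefficients. We attach to every $G\,|\,V$ a finite dimensional algebra generated by monodromy, and prove a Springer correspondence for it. Among the new algebras are the $K$-rings of all smooth toric Fano varieties. Among the new Springer representations are the monodromy representations of projective hypersurfaces and of their Fano varieties.

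## 1. Introduction

Let $X$ be a smooth closed subvariety of a complex vector space $V$. As $t\to0$, the dilates $tX$ converge to the *asymptotic cone* $\mathrm{as}(X)$. The cohomology groups of the Milnor fibers of this degeneration are the stalks of a perverse sheaf $P_X$, the *sheaf of nearby cycles*. One would like to describe this sheaf, its endomorphisms, and its behavior when $X$ varies.

Springer theory does this when $X$ is a regular semisimple orbit in a semisimple Lie algebra. The algebra $\mathrm{End}(P_X)$ is the group algebra of the Weyl group $W$, and the simple summands of $P_X$ correspond to the irreducible representations of $W$ [BM]. The Fourier transform of each summand is the intersection homology extension of the corresponding local system, twisted by the sign character [HK].

Grinberg ([Gr1], with corrections in [Gr3]) generalized this to the general fiber of the quotient map $f:V\to Q=G\backslash\!\backslash V$, for $G\,|\,V$ *polar* in the sense of [DK] and either visible or of rank one. There $\mathrm{End}(P_X)$ is a Hecke algebra of a complex reflection group. Grinberg, Vilonen and Xue ([GVX1], [GVX2]) allowed twisted coefficients. Bellamy, Nevins and Stafford [BNS] proved related results for $D$-modules. All of these works concern polar representations.

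The nearby cycle arguments use polarity in two ways. It makes $X$ transverse to infinity, so that the main theorem of [Gr2] applies. It also identifies the critical points of a linear function on $X$ with an orbit of the reflection group. A general representation has no reflection group, and its closed orbits need not be transverse to infinity.

Our main result (Theorem 3.1) says that the theory exists nonetheless. Let $G\,|\,V$ be *any* representation of a connected reductive group. Let $X$ be any closed orbit, or a general fiber of $f$. Then
$$\mathcal F P_X\cong \mathrm{IC}(\mathcal L),\tag{1}$$
where $\mathcal F$ is the Fourier transform and $\mathcal L$ is a local system on an open part of an irreducible cone. For a closed orbit, this cone is all of $V^*$.

The other assertions of Theorem 3.1 form a Springer correspondence. Write $P_\lambda$ for the sheaf attached to $f^{-1}(\lambda)$. Suppose that a simple perverse sheaf $T$ is a quotient of $P_\lambda$ for general $\lambda$. Then the spaces $\mathrm{Hom}(P_\lambda,T)$ form an *irreducible* local system on an open part of $Q$. Up to complex conjugation and an explicit sign, the pull-back of this local system is the one that defines $\mathcal FT$. The local systems so obtained are the simple modules of a finite dimensional algebra $A$.

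When $P_\lambda$ has no moduli, $A=\mathrm{End}(P_\lambda)$. This covers all the representations of [Gr1] and many others, such as binary forms of any degree. In general $A$ is the endomorphism ring of a canonical quotient of $P_\lambda$. We do not obtain a presentation of $A$ in all cases. However, when the general orbit is closed with finite stabilizer, Theorem 5.1 shows that $A$ acts on the cohomology of a large class of Hessenberg varieties.

The proof compares $P_X$ with its complex conjugate. On $\bar V\times V$ the Hermitian form is a holomorphic function, and the unit ball of the diagonal is convex. A Runge type theorem for this ball shows that every morphism out of $P_X$ is detected by the Fourier transform along the conjugate of $X$ (Proposition 4.2). This idea was suggested by Kashiwara's Hermitian duality [Ka] and Sabbah's study of it under nearby cycles [Sa], though we use neither result. A Hermitian metric is also used in [GVX2], to match base points in $V$ and $V^*$.

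## 2. Background

**Notations.** Sheaves are complexes of vector spaces over a field $k$, and functors are derived. Perverse sheaves are algebraically constructible, with the conventions of [BBD]. Verdier duality is $\mathbb D$, and $\mathcal H^j$ denotes a cohomology sheaf. A sheaf on a vector space is *conic* if it is locally constant along $\mathbb C^*$-orbits.

For an irreducible variety $Y$, we write $\mathrm{IC}(Y,\mathcal L)$ for the intermediate extension of a local system given on a smooth dense open subset. These *IC sheaves on $Y$* are exactly the perverse sheaves on $Y$ with no nonzero subobject or quotient of smaller support. The functor $\mathrm{IC}$ is fully faithful and preserves injections.

"For general $\lambda$" means for all $\lambda$ in a dense Zariski open set, which may depend on the objects already named.

### 2.1 Specialization to the Asymptotic Cone

Let $V\cong\mathbb C^d$, and let $\mathcal K$ be a perverse sheaf on $V$. Let $\tilde{\mathcal K}$ be its pull-back to $V\times\mathbb R_{>0}$ by $(x,t)\mapsto x/t$. Let $j$ and $i$ be the inclusions of $V\times\mathbb R_{>0}$ and $V\times\{0\}$ in $V\times\mathbb R$. Put
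$$\Psi\mathcal K=i^*j_*\tilde{\mathcal K}.$$
This is the usual sheaf of nearby cycles of the corresponding family over $\mathbb C^*$. It is perverse and conic, and $\Psi$ commutes with $\mathbb D$ (see [KS], [Sc], [Gr2]). The sheaf $P_X$ is $\Psi(k_X[\dim X])$.

### 2.2 The Fourier Transform

Fix a Hermitian metric $\langle\,,\rangle$ on $V$, linear in the first variable. It identifies $V^*$ with the conjugate space $\bar V$. The varieties $V$ and $\bar V$ have the same points, the same Zariski closed sets and the same perverse sheaves. We therefore regard the Fourier transform as acting on sheaves on $V$:
$$\mathcal FT=p_{1!}\big((p_2^*T)_Z\big)[d],\qquad Z=\{(x,y)\in V\times V\mid \mathrm{Re}\,\langle y,x\rangle\le0\}.$$
It is an autoequivalence of the category of conic perverse sheaves. It commutes with $\mathbb D$ up to the map $x\mapsto -x$ ([Bry], [KS, Sections 3.7, 10.3]).

**Lemma 2.1.** *Let $Y\subset V$ be a closed complex cone. If the microsupport of $\mathcal K$ lies in $V\times Y$, then $\mathcal F\Psi\mathcal K$ is supported on $Y$.*

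*Proof.* Every covector in the microsupport of $\tilde{\mathcal K}$ has its $V^*$-component in $Y$. The estimates for $j_*$ and $i^*$ in [KS, Theorem 6.3.1, Corollary 6.4.4] only change $dt$-components and take limits. So the microsupport of $\Psi\mathcal K$ lies in $V\times Y$. The Fourier transform exchanges the two factors [KS, Theorem 5.5.5]. $\Box$

### 2.3 Geometry of the General Fiber

Let $G\,|\,V$ be a rational representation of a connected reductive group. Choose the metric to be invariant under a maximal compact subgroup $K$. The dual action becomes $g\mapsto(g^*)^{-1}$, which is the given action composed with the Cartan involution. Thus $\mathcal F$ preserves $G$-equivariance, and so does $\Psi$. Since $G$ is connected, subquotients of equivariant perverse sheaves are equivariant.

Let $f:V\to Q$ be the quotient map, $r=\dim Q$, and $F_\lambda=f^{-1}(\lambda)$. Let $O_\lambda$ be the closed orbit in $F_\lambda$. A vector is *minimal* if it has the least length in its orbit.

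**Theorem 2.2** ([KN], [Lu], [Sw]).

*(i) The minimal vectors of a closed orbit $O$ form one $K$-orbit. It is a deformation retract of $O$, of real dimension $\dim_{\mathbb C}O$. A minimal vector $y$ satisfies $y\perp\mathfrak gy$, and $G_y$ is the complexification of $K_y$.*

*(ii) The principal stratum $Q^\circ\subset Q$ is smooth, conic, open and dense, and $f$ is smooth over it. For $\lambda\in Q^\circ$, the slice representation at a point of $O_\lambda$ is the sum of an $r$-dimensional trivial representation and a representation with only constant invariants.*

*(iii) The set $Y^\circ=\bigcup_{\lambda\in Q^\circ}O_\lambda$ is a smooth closed subvariety of $f^{-1}(Q^\circ)$. Both $Y^\circ$ and its set of minimal vectors are fiber bundles over $Q^\circ$.*

Let $Y$ be the closure of $Y^\circ$. It is an irreducible cone of dimension $r+\dim O_\lambda$, for $\lambda\in Q^\circ$. The representation is *stable* if $Y=V$, that is, if the general orbit is closed. For $B\subset Q^\circ$, put $Y_B=Y\cap f^{-1}(B)$.

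**Lemma 2.3.** *For $\lambda\in Q^\circ$ and $x\in F_\lambda$, we have $(T_xF_\lambda)^\perp\subset Y$.*

*Proof.* Consider the following subvarieties of $V\times\bar V$:
$$C=\{(x,y)\mid f(x)\in Q^\circ,\ y\perp T_xF_{f(x)}\},\qquad C'=\{(x,y)\mid y\in Y^\circ,\ x\perp\mathfrak gy\}.$$
Both are vector bundles over irreducible varieties, and both have dimension $d+r$. So it suffices to show that $C'$ lies in the closure of $C$; the two closures then coincide. Both are stable under $(x,y)\mapsto(gx,(g^*)^{-1}y)$, so we may take $y$ minimal.

Put $M=G_y$ and $N=(\mathfrak gy)^\perp$. Then $y\in N^M$, and there is an orthogonal decomposition $N=N^M\oplus U$ in which $U$ has only constant $M$-invariants. For $x\in N$, the map $f$ is constant on $x+U$. Hence $\mathfrak gx+U\subset\ker d_xf$. At $x=y$ the left side has codimension $r$, so equality holds for general $x\in N$.

Now $y\perp U$. Also $y\perp\mathfrak gx$, because $\mathfrak g$ is stable under adjoints. Thus $(x,y)\in C$ for general $x\in N$. $\Box$

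We also need a substitute for the sign character. Choose an invariant quadratic form on $\mathfrak g$ which is positive definite on $\mathfrak k$. For $y\in Y^\circ$, it induces a nondegenerate form on the line $\det(\mathfrak g/\mathfrak g_y)$. The vectors of square one form an equivariant double cover of $Y^\circ$. Let $\varepsilon$ be the associated rank one local system. At a minimal vector, the two sheets are the two orientations of $\mathfrak k/\mathfrak k_y$. For the adjoint representation, $\varepsilon$ is the sign character of $W$.

**Lemma 2.4.** *Let $\mathcal L$ be a local system on a closed orbit $O$ of dimension $n$. Then $H^i_c(O,\mathcal L)=0$ for $i<n$. If $O=O_\lambda$ with $\lambda\in Q^\circ$, then*
$$H^n_c(O,\mathcal L)\cong H^0(O,\mathcal L\otimes\varepsilon),$$
*naturally in $\mathcal L$ and compatibly with transport in $\lambda$.*

*Proof.* We have $H_c^i(O,\mathcal L)=H_{2n-i}(O,\mathcal L)$. Retract $O$ onto its minimal vectors, and apply Poincaré duality to this closed $n$-manifold. Its twisted fundamental class varies continuously by Theorem 2.2(iii). $\Box$

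## 3. The Main Theorem

### 3.1 Statement of the Theorem

For $\lambda\in Q^\circ$, put $P_\lambda=\Psi(k_{F_\lambda}[d-r])$. Let $T$ be a conic perverse sheaf. For general $\lambda$, the spaces $\mathrm{Hom}(P_\lambda,T)$ form a local system (see Section 4.4). We denote it by $\mathcal R(T)$.

**Theorem 3.1.** *Let $G\,|\,V$ be any rational representation of a connected reductive group, and let $k$ be any field.*

*(i) Let $X$ be a closed orbit, or a fiber $F_\lambda$ with $\lambda\in Q^\circ$. Let $\mathcal N$ be an equivariant local system on $X$. Then $\mathcal F\Psi(\mathcal N[\dim X])$ is an IC sheaf, on $V$ in the first case and on $Y$ in the second.*

*(ii) There are a dense open set $B\subset Q^\circ$, a perverse sheaf $P$, and surjections $P_\lambda\to P$ for $\lambda\in B$, such that*
$$\mathcal FP\cong\mathrm{IC}(Y,\,f^*\mathcal R(P)\otimes\varepsilon).$$
*They have the following universal property. Let $T$ be an equivariant conic perverse sheaf such that $\mathcal FT$ is an IC sheaf on $Y$. Then, for general $\lambda$, every morphism $P_\lambda\to T$ factors through $P$.*

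*(iii) Put $A=\mathrm{End}(P)$ and fix $\lambda\in B$. The left $A$-module $\mathcal R(P)_\lambda$ is free on the surjection $P_\lambda\to P$. A loop $\gamma$ acts on $\mathcal R(P)_\lambda\cong A$ by right multiplication by $\mu(\gamma)^{-1}$, where $\mu:\pi_1(B,\lambda)\to A^\times$ is a homomorphism. The induced map $k[\pi_1(B,\lambda)]\to A$ is surjective.*

*(iv) The map $T\mapsto\mathcal R(T)$ is a bijection on isomorphism classes*
$$\left\{\begin{array}{c}\text{simple perverse sheaves that are}\\ \text{quotients of }P_\lambda\text{ for general }\lambda\end{array}\right\}\longleftrightarrow\{\text{simple right }A\text{-modules}\}.$$
*For every such $T$, we have $\mathcal FT\cong\mathrm{IC}(Y,\,f^*\mathcal R(T)\otimes\varepsilon)$.*

*(v) If the $P_\lambda$ are mutually isomorphic for general $\lambda$, then $P\cong P_\lambda$. This holds whenever the cones $\mathrm{as}(F_\lambda)$, for general $\lambda$, lie in a fixed finite union of orbits. If in the latter case $G\,|\,V$ is stable, then $\dim A=\deg F_\lambda$.*

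In (iv), right $A$-modules are regarded as local systems by the rule in (iii). We call the simple ones the *Springer representations* of $G\,|\,V$.

**Remark 3.2.** Under the hypotheses of [Gr1], the $P_\lambda$ are mutually isomorphic [Gr1, Proposition 2.4]. Then $P$, $A$ and $\mu$ are the objects studied there. Parts (ii) and (iii) also express the holonomy of $\mathcal FP$ through $\mu$, which [Gr1, Theorem 6.1] does for symmetric spaces. For the adjoint representation, part (iv) is the Springer correspondence, including the modular one of Juteau [J].

### 3.2 Examples

**Example 3.3. Toric Fano Varieties.** Let $X_\Sigma$ be a smooth toric Fano variety of dimension $n$, with primitive ray generators $w_1,\dots,w_d\in\mathbb Z^n$. Let $G=(\mathbb C^*)^n$ act on $\mathbb C^d$ with weights $w_i$. We claim that
$$\mathrm{End}(P_\lambda)=A\cong K_0(X_\Sigma)\otimes k.$$

The convex hull $\Delta$ of the $w_i$ contains $0$ in its interior, so the orbits in $(\mathbb C^*)^d$ are closed. The projective closure of such an orbit is a toric variety with polytope $\Delta$. The vertices of each facet of $\Delta$ form a lattice basis. Hence the asymptotic cone is the union of the coordinate subspaces $\mathbb C^I$, where $I$ runs over the proper faces. This is a finite union of orbits. By part (v), $\dim A$ is the normalized volume of $\Delta$, which is its number of facets.

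The sheaves $P$ and $\mathcal FP$ are constructible for the coordinate stratification, and $\varepsilon$ is trivial. Thus $\mu$ factors through $\pi_1((\mathbb C^*)^d/G)=\mathrm{Pic}\,X_\Sigma$. Let $z_i$ be the holonomy of $\mathcal FP$ around the $i$-th coordinate hyperplane. The operator $\prod_{i\in I}(z_i-1)$ factors through the iterated vanishing cycles along these hyperplanes. If $I$ is not a proper face, these vanish at a general point of the intersection, since the conormal bundle of $\mathbb C^I$ is not in the microsupport of $P$.

The quotient of $\mathbb Z[\mathrm{Pic}\,X_\Sigma]$ by these products is $K_0(X_\Sigma)$, which is free of rank equal to the number of facets [BH1]. So the surjection $K_0(X_\Sigma)\otimes k\to A$ is an isomorphism.

For $X_\Sigma=\mathbb P^{d-1}$, this is the algebra $k[z]/(z-1)^d$ of [Gr1, Example 3.8]. The appearance of $K_0$ is parallel to its role in the theory of hypergeometric systems [BH2].

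**Example 3.4. Binary Forms.** Let $SL_2$ act on the forms of degree $m\ge5$. This representation is stable, and is neither polar nor visible. By [AF], the closure of a general orbit in $\mathbb P^m$ has degree $m(m-1)(m-2)$, and its boundary consists of the orbits of $x^m$ and $x^{m-1}y$. So $\mathrm{as}(F_\lambda)$ lies in the union of three fixed orbits. The map from $F_\lambda$ to its projectivization has degree two for $m$ odd, and one for $m$ even. By part (v),
$$\dim\mathrm{End}(P_\lambda)=\begin{cases}2m(m-1)(m-2),& m\text{ odd},\\ m(m-1)(m-2),& m\text{ even}.\end{cases}$$
This algebra is generated by monodromy, and $\mathcal FP_\lambda$ is the IC extension of its regular representation.

### 3.3 A Remark on the Degree of Generality

Part (i) does not follow from [Gr2]. On the closed $\mathbb C^*$-orbit $\{(s,s^2,s^{-1})\}$, the angle between $x$ and $T_xX$ is of order $\|x\|^{-1/2}$ as $s\to\infty$. Transversality to infinity requires it to be $O(\|x\|^{-1})$.

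Part (i) fails for closures of arbitrary orbits. Consider the parabola $\{(s,s^2)\}$. Its sheaf $P_X$ is the sum of the constant sheaf on a line and a Kummer sheaf on that line. Their Fourier transforms have different supports.

Part (i) also fails for groups that are not reductive. The counterexample $x^2y+y^2z=1$ of [Gr1, Remark 3.6] is a closed orbit of a two-dimensional solvable linear group.

Finally, one cannot always take $P=P_\lambda$. For $\mathbb C^*$ acting with weights $1,1,-1,-1$, the cone $\mathrm{as}(F_\lambda)$ is a pair of lines that moves with $\lambda$.

## 4. Proof of the Main Theorem

### 4.1 A Preliminary Lemma

The following is a standard consequence of the Morse-theoretic proof of Artin's vanishing theorem (see [GM], [KS, Section 10.3], [Sc, Chapter 6]).

**Lemma 4.1.** *Let $\mathcal B\in{}^pD^{\le0}(\mathbb C^N)$ be algebraically constructible. Let $C=\{\rho\le1\}$, where $\rho$ is a positive definite real quadratic form. Then $H^0(\mathbb C^N,\mathcal B)\to H^0(C,\mathcal B)$ is surjective.*

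*Proof.* Fix an algebraic Whitney stratification adapted to $\mathcal B$. For a general real linear form $\ell$, the function $\rho+\ell$ is a proper stratified Morse function with finitely many critical points. It is strictly plurisubharmonic, so its index on a stratum of complex dimension $s$ is at most $s$. The normal Morse data of $\mathcal B$ along that stratum lie in degrees $\le-s$. Hence
$$H^i(\mathbb C^N,\{\rho+\ell\le c\};\mathcal B)=0$$
for $i>0$ and every regular value $c$. So restriction to each such sublevel set is surjective in degree zero. These sets include a basis of neighborhoods of $C$. Pass to the limit. $\Box$

### 4.2 Comparison with the Complex Conjugate

The next proposition is the main step. It involves no group action.

**Proposition 4.2.** *Let $\mathcal K$ be any perverse sheaf on $V$, and $T$ any conic perverse sheaf. There is an injection, natural in $T$,*
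$$\theta:\mathrm{Hom}(\Psi\mathcal K,T)\hookrightarrow H_c^{-d}(V,\ \mathbb D\mathcal K\otimes\mathcal FT).$$

*Proof.* We construct the transpose of $\theta$ and show that it is surjective.

**Step 1.** Give $\mathbb V=V\times V$ the complex structure of $\bar V\times V$. Then $q(x,y)=\langle y,x\rangle$ is a polynomial, and $H=q^{-1}(1)$ is a complex hypersurface. For a sheaf on $\mathbb V$, a prime will denote restriction to $\mathbb V\setminus H$ followed by extension by zero. We use the same notation on $\mathbb V\times\mathbb R_{>0}$.

Put $\tilde{\mathcal B}=\tilde{\mathcal K}\boxtimes\mathbb DT$ on $\mathbb V\times\mathbb R_{>0}$, and let $\mathcal B_t$ be its restriction to $\mathbb V\times\{t\}$. Each $\mathcal B_t$ is perverse on $\mathbb V$, since $\mathcal K$ is perverse on $\bar V$. Hence $\mathcal B_t'\in{}^pD^{\le0}(\mathbb V)$. By the Künneth formula,
$$\mathcal B_0:=i^*j_*\tilde{\mathcal B}=\Psi\mathcal K\boxtimes\mathbb DT.$$

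The map $(x,y,z)\mapsto(x,zy)$ identifies $H\times\{\mathrm{Re}\,z>0\}$ with $\mathbb V\setminus Z$. Since $T$ is conic, $\tilde{\mathcal B}$ is pulled back over this open set from $H\times\mathbb R_{>0}$. This has two consequences. First, $i^*j_*$ commutes with restriction to $H$, so
$$i^*j_*\tilde{\mathcal B}'=\mathcal B_0'.$$
Second,
$$H^0(\mathbb V,\mathcal B_1')=H^0(\mathbb V,H;\mathcal B_1)=H^0(\mathbb V,\mathbb V\setminus Z;\mathcal B_1).$$
By Verdier duality and the projection formula, the dual of this space is
$$H_c^0(Z,\mathbb D\mathcal K\boxtimes T)=H_c^{-d}(V,\mathbb D\mathcal K\otimes\mathcal FT).$$

**Step 2.** Let $D=\{(x,x)\mid\|x\|\le1\}$. Then $D\cap H=\partial D$. Since $\Psi\mathcal K\otimes\mathbb DT$ is conic,
$$H^0(D,\mathcal B_0')=H^0(D,\partial D;\Psi\mathcal K\otimes\mathbb DT)=H^0_c(V,\Psi\mathcal K\otimes\mathbb DT).$$
The dual of this space is $\mathrm{Hom}(\Psi\mathcal K,T)$.

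**Step 3.** The action $s\cdot(x,y,t)=(sx,s^{-1}y,st)$ of $\mathbb R_{>0}$ preserves $q$, and $\tilde{\mathcal B}'$ is constant along its orbits. Every slice $\mathbb V\times\{t\}$ is a cross-section. Therefore restriction gives an isomorphism
$$H^0(\mathbb V\times\mathbb R_{>0},\tilde{\mathcal B}')\cong H^0(\mathbb V,\mathcal B_t')\quad\text{for every }t>0.\tag{2}$$
Using (2) with $t=1$, define $\theta$ as the transpose of the restriction map
$$H^0(\mathbb V\times\mathbb R_{>0},\tilde{\mathcal B}')\longrightarrow H^0(D,\mathcal B_0').\tag{3}$$

**Step 4.** The ellipsoids
$$\{\tfrac14\|x+y\|^2+a\|x-y\|^2\le1+a^{-1}\},\qquad a\gg0,$$
form a basis of neighborhoods of $D$. So any class in $H^0(D,\mathcal B_0')$ comes from a class
$$c\in H^0(C\times(0,\eta),\tilde{\mathcal B}'),$$
where $C$ is one of these ellipsoids and $\eta>0$.

The push-forward of $\tilde{\mathcal B}'$ along $C\times\mathbb R_{>0}\to\mathbb R_{>0}$ is semialgebraically constructible. After decreasing $\eta$, it is locally constant on $(0,\eta)$. Fix $t\in(0,\eta)$. By proper base change, restriction gives
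$$H^0(C\times(0,\eta),\tilde{\mathcal B}')\cong H^0(C,\mathcal B_t').$$
By Lemma 4.1, the image of $c$ extends to a class in $H^0(\mathbb V,\mathcal B_t')$. By (2), this class extends to $\mathbb V\times\mathbb R_{>0}$, and the extension restricts to $c$. Thus (3) is surjective. $\Box$

### 4.3 The Fourier Transform Is an IC Sheaf

We prove part (i). Put $\mathcal K=\mathcal N[\dim X]$, and let $O$ be the closed orbit in $X$. Put $Y_X=V$ in the first case and $Y_X=Y$ in the second. In both cases,
$$X\cap Y_X=O,\qquad \dim X-d=\dim O-\dim Y_X.$$
By Lemmas 2.1 and 2.3, $\mathcal F\Psi\mathcal K$ is supported on $Y_X$.

Let $T$ be an equivariant conic perverse sheaf with $\mathcal FT$ supported on $Y_X$. Put
$$\mathcal L_T=\mathcal H^{-\dim Y_X}(\mathcal FT).$$
The cohomology sheaves of $\mathcal FT$ vanish in lower degrees. By equivariance, all of them are locally constant on $O$. Apply the vanishing in Lemma 2.4 to the hypercohomology spectral sequence on $O$. Proposition 4.2 becomes an injection
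$$\mathrm{Hom}(\Psi\mathcal K,T)\hookrightarrow H_c^{\dim O}(O,\ \mathcal N^*\otimes\mathcal L_T).\tag{4}$$

If the support of $\mathcal FT$ is smaller than $Y_X$, then $\mathcal L_T=0$, and so $\mathrm{Hom}(\Psi\mathcal K,T)=0$. Thus $\mathcal F\Psi\mathcal K$ has no nonzero quotient of smaller support. The same statement for $\mathcal N^*$, together with duality, excludes subobjects of smaller support. This proves part (i).

### 4.4 The Algebra $A$

In this section, a *local system on $Q$* means a local system on a dense conic open subset of $Q^\circ$, taken up to shrinking. Restriction to a smaller dense Zariski open set is surjective on fundamental groups. So it changes neither subobjects nor morphisms.

Let $\mathcal C$ be the category of equivariant conic perverse sheaves $T$ with $\mathcal FT$ supported on $Y$. For $T\in\mathcal C$, the sheaf $\mathcal FT$ is a shifted local system over some $Y_B$. Hence the spaces $H^0(O_\lambda,\mathcal L_T\otimes\varepsilon)$ form a local system $\mathcal M(T)$ on $Q$, and
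$$f^*\mathcal M(T)\otimes\varepsilon\subset\mathcal L_T\quad\text{over }Y_B.$$
For every $\lambda\in Q^\circ$, the injection (4) and Lemma 2.4 give a natural injection
$$\theta_\lambda:\mathrm{Hom}(P_\lambda,T)\hookrightarrow H^0(O_\lambda,\mathcal L_T\otimes\varepsilon).$$

**Lemma 4.3.** *For general $\lambda$, the maps $\theta_\lambda$ form an embedding of local systems $\mathcal R(T)\subset\mathcal M(T)$.*

*Proof.* Let $\mathcal K$ be the constant sheaf on the graph of $f$ in $V\times Q^\circ$, shifted by $d-r$. Let $\mathcal P=\Psi\mathcal K$, where only the factor $V$ is dilated. Steps 1–3 of the proof of Proposition 4.2 apply with $Q^\circ$ as an extra factor, and with push-forward to $Q^\circ$ in place of cohomology. They give a morphism of sheaves on $Q^\circ$,
$$\mathrm{pr}_*\mathcal B_1'\longrightarrow \mathrm{pr}_!(\mathcal P\otimes\mathbb DT).$$

The source is formed algebraically on $\bar V\times V\times\bar Q^\circ$, and the target on $V\times Q^\circ$. We apply the generic topological triviality of stratified algebraic maps [V] to each. Over a dense Zariski open set, both have locally constant cohomology, and their formation commutes with restriction to a fiber. The same holds for the formation of $\mathcal P$.

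The dual of $\mathcal H^0$ of the target has fibers $\mathrm{Hom}(P_\lambda,T)$. This defines $\mathcal R(T)$, for any conic perverse $T$. The dual of $\mathcal H^0$ of the source is $\mathcal H^{-r}(f_!\mathcal FT)$, which is $\mathcal M(T)$ by Lemma 2.4. The map on fibers is $\theta_\lambda$. $\Box$

**Lemma 4.4.** *Let $T'\subset T$ in $\mathcal C$. A morphism $\phi:P_\lambda\to T$ factors through $T'$ if and only if $\theta_\lambda(\phi)$ is a section of $\mathcal L_{T'}\otimes\varepsilon$.*

*Proof.* Necessity follows from naturality. Conversely, under this condition $\theta_\lambda$ kills the composite $P_\lambda\to T/T'$. Since $\theta_\lambda$ is injective, the composite is zero. $\Box$

For a local system $\mathcal E$ on $Q$, define $S(\mathcal E)\in\mathcal C$ by
$$\mathcal FS(\mathcal E)=\mathrm{IC}(Y,f^*\mathcal E\otimes\varepsilon).$$
The orbits $O_\lambda$ are connected. So $S$ is fully faithful, $\mathcal M(S(\mathcal E))=\mathcal E$, and every local subsystem of $f^*\mathcal E\otimes\varepsilon$ comes from a subsystem of $\mathcal E$. We call $\mathcal E$ *admissible* if $\mathcal R(S(\mathcal E))=\mathcal E$. We call it *cyclic* if it is generated under holonomy by one vector.

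**Lemma 4.5.**

*(i) Let $T\in\mathcal C$ be such that $\mathcal FT$ is an IC sheaf on $Y$. Every subsystem $\mathcal E\subset\mathcal R(T)$ is admissible, and $S(\mathcal E)\subset T$.*

*(ii) Subobjects, quotients and finite sums of admissible systems are admissible.*

*(iii) Let $\mathcal E$ be admissible, let $\lambda$ be general, and let $u\in\mathcal E_\lambda$ generate $\mathcal E$. Then $\theta_\lambda^{-1}(u):P_\lambda\to S(\mathcal E)$ is surjective.*

*(iv) Cyclic admissible systems have bounded rank.*

*Proof.* (i) We have $f^*\mathcal E\otimes\varepsilon\subset\mathcal L_T$, so $S(\mathcal E)\subset T$. For general $\lambda$, every vector of $\mathcal E_\lambda$ equals $\theta_\lambda(\phi)$ for some $\phi:P_\lambda\to T$. By Lemma 4.4, $\phi$ factors through $S(\mathcal E)$.

(ii) Subobjects are covered by (i). Quotients and sums follow from the naturality of $\theta_\lambda$.

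(iii) Let $T'$ be the image. Then $\mathcal L_{T'}$ comes from a subsystem of $\mathcal E$ containing $u$, hence from all of $\mathcal E$. So $\mathcal F(S(\mathcal E)/T')$ has support smaller than $Y$. It is a quotient of an IC sheaf on $Y$, so it vanishes.

(iv) Suppose that a sequence of such systems has unbounded rank. Since $\mathbb C$ is uncountable, one $\lambda$ is general for all of them. By (iii), their ranks are at most the generic rank of $\mathcal FP_\lambda$ on $Y$, a contradiction. $\Box$

We now prove parts (ii)–(iv) of the theorem. Choose a cyclic admissible system $\mathcal E$ of maximal rank. Put $P=S(\mathcal E)$, so that $\mathcal R(P)=\mathcal E$ and $A=\mathrm{End}(\mathcal E)$. Choose $B$ so that $\theta_\lambda:\mathrm{Hom}(P_\lambda,P)\to\mathcal E_\lambda$ is bijective for $\lambda\in B$. For each $\lambda\in B$, choose a generator $u_\lambda\in\mathcal E_\lambda$. Lemma 4.5(iii) gives the surjections $P_\lambda\to P$.

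**Claim.** *For admissible $\mathcal E'$ defined at $\lambda\in B$, evaluation at $u_\lambda$ is a bijection $\mathrm{Hom}(\mathcal E,\mathcal E')\to\mathcal E'_\lambda$.*

It is injective because $u_\lambda$ generates. Given $u'\in\mathcal E'_\lambda$, consider the subsystem of $\mathcal E\oplus\mathcal E'$ generated by $(u_\lambda,u')$. It is cyclic and admissible, and it maps onto $\mathcal E$. By maximality of the rank, it maps isomorphically. It is therefore the graph of a morphism taking $u_\lambda$ to $u'$. This proves the claim.

Let $T$ be as in part (ii), let $\lambda$ be general, and let $\phi:P_\lambda\to T$. By Lemma 4.5(i) and the claim, there is a morphism $\mathcal E\to\mathcal R(T)$ taking $u_\lambda$ to $\theta_\lambda(\phi)$. The composite
$$P_\lambda\to P\to S(\mathcal R(T))\subset T$$
has the same image under $\theta_\lambda$ as $\phi$, so it equals $\phi$. This proves part (ii).

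The claim for $\mathcal E'=\mathcal E$ says that $\mathcal E_\lambda$ is free over $A$ on $u_\lambda$. Define $\mu$ by $\gamma\cdot u_\lambda=\mu(\gamma)^{-1}u_\lambda$. Holonomy commutes with $A$. Hence $\mu$ is a homomorphism, and $\gamma\cdot au_\lambda=a\mu(\gamma)^{-1}u_\lambda$. Since $u_\lambda$ generates $\mathcal E$, the elements $\mu(\gamma)$ span $A$. This proves part (iii).

By the claim and Lemma 4.5(ii), the admissible systems are exactly the quotients of finite sums of copies of $\mathcal E$. These are the finite dimensional right $A$-modules. If $\mathcal E'$ is a simple one, then $S(\mathcal E')$ is simple. It is a quotient of the general $P_\lambda$, and $\mathcal R(S(\mathcal E'))=\mathcal E'$.

Conversely, let $T$ be a simple quotient of the general $P_\lambda$. By part (i), $\mathcal FT$ is an IC sheaf on $Y$. By Lemma 4.5(i), $\mathcal R(T)$ is admissible and $0\ne S(\mathcal R(T))\subset T$. So $T=S(\mathcal R(T))$, and $\mathcal R(T)$ is simple. This proves part (iv).

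### 4.5 The Case of Finitely Many Orbits

We prove part (v). Suppose that the general $P_\lambda$ is isomorphic to a fixed sheaf $T$. By parts (i) and (ii), an isomorphism $P_\lambda\to T$ factors through the surjection $P_\lambda\to P$. So this surjection is an isomorphism.

Next suppose that the cones $\mathrm{as}(F_\lambda)$ lie in a fixed finite union $E$ of orbits. After shrinking $B$, the sheaf $\mathcal P$ of Lemma 4.3 restricts to $P_\lambda$ on each fiber, and vanishes outside $E\times B$. It is equivariant. So, after shrinking $B$ again, its cohomology sheaves are locally constant on $O\times B$ for each orbit $O\subset E$. Over a ball in $B$, it is therefore pulled back from $V$ [KS, Section 2.7]. Thus the $P_\lambda$ are mutually isomorphic.

Assume in addition that $G\,|\,V$ is stable, and write $F=F_\lambda$ for a general fiber. By parts (ii) and (iii), $\dim A$ is the generic rank of $\mathcal FP_\lambda$. This is the multiplicity of $T_0^*V$ in the characteristic cycle of $P_\lambda$. That cycle depends only on the Euler characteristics of the stalks, so it is independent of $k$. It is the limit as $t\to0$ of the conormal cycles of $tF$ [Gi]. So $\dim A$ is the number of critical points of $\langle\,\cdot\,,y\rangle$ on $F$, for general $y$.

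These critical points form the intersection of $F$ with the linear space $N=(\mathfrak gy)^\perp$, which has complementary dimension. They are nondegenerate by Sard's theorem. The kernel of the Hessian at $x$ is $T_xF\cap N$, so the intersection is transverse.

It remains to exclude intersections at infinity. The cone $\mathrm{as}(F)$ has finitely many orbits, so each of them is conic. Let $O$ be a nonzero one. The nonempty fibers of $T^*_OV\to V^*$ have positive dimension, so this map is not dominant. Hence $N\cap O=\emptyset$ for general $y$. By Bézout's theorem, $\dim A=\deg F$. This completes the proof of Theorem 3.1. $\Box$

## 5. Hessenberg Varieties

We now construct Springer representations geometrically. Take $k=\mathbb C$. Assume that the general orbit is closed and has finite stabilizer. Then $Y=V$, and $\varepsilon$ is trivial.

Let $\nu:\mathbb C^*\to G$ be a cocharacter, and let $m\ge0$ be an integer. Write $V=V_{\le m}\oplus V_{>m}$ according to the weights of $\nu$. Let $G_\le$ and $G_\ge$ be the opposite parabolic subgroups defined by $\nu$. They preserve $V_{\le m}$ and $V_{>m}$ respectively. The *Hessenberg variety* of $v\in V$, in the sense of [GKM], is
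$$\mathrm{Hess}_v=\{gG_\le\in G/G_\le\mid v\in gV_{\le m}\}.$$
It is the fiber over $v$ of the proper map $\pi':G\times_{G_\le}V_{\le m}\to V$. For general $v$, the spaces $H^j(\mathrm{Hess}_v)^{G_v}$ form a local system on $Q$.

**Theorem 5.1.** *Every irreducible constituent of the local system $H^j(\mathrm{Hess}_v)^{G_v}$ is a Springer representation of $G\,|\,V$. Its monodromy factors through $A$.*

For symmetric matrices, the relation between Hessenberg varieties and Hecke algebras was found in [CVX]. We need the following real form of Braden's hyperbolic localization theorem [Bra].

**Lemma 5.2.** *Let $\mathbb R_{>0}$ act diagonally on a real vector space $E=E^+\oplus E^-$, with positive weights on $E^+$ and negative weights on $E^-$. Let $J$ be locally constant along the orbits. Then restriction gives*
$$R\Gamma_{E^+}(E,J)\cong R\Gamma_{\{0\}}(E^-,J).$$

*Proof.* Choose continuous functions $|\cdot|$ on $E^\pm$, positive away from zero and homogeneous of degree $\pm1$. The action contracts $E^+$, so the left side is the stalk at zero of $R\Gamma_{E^+}J$. It therefore suffices to compare $H^*(E^-\setminus0,J)$ with the limit, as $\delta\to0$, of the cohomology of
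$$\{|x^+|<\delta,\ 0<|x^-|<\delta\}.$$
Every orbit that meets this set meets it in an interval. The set flows onto $\{|x^+|<\delta^2,\ |x^-|=1\}$. These sets shrink to the compact cross-section $\{|x^-|=1\}$ of $E^-\setminus0$. $\Box$

Conjugate $\nu$ so that $\nu(S^1)\subset K$. Put $L=G_\le\cap G_\ge$ and $K_L=K\cap L$. Set
$$n=\dim G,\qquad p=\dim G/G_\ge,\qquad u=\dim V_{>m},\qquad h=p-u.$$
Let $I=\pi_*\mathbb C[p+u]$, where $\pi:G\times_{G_\ge}V_{>m}\to V$ is the action map. We work in the equivariant derived category [BL].

**Lemma 5.3.** *For general $\lambda$ and $v\in F_\lambda$, we have $\mathrm{Ext}^j_G(P_\lambda,I)\cong H^{j+h}(\mathrm{Hess}_v)^{G_v}$.*

*Proof.* Take $v$ minimal, and put $M=G_v\subset K$. By generic smoothness of $\pi'$, the variety $\mathrm{Hess}_v$ is empty or smooth of pure dimension $h$, and $F_\lambda$ is transverse to $V_{\le m}$.

The space $G_\ge/K_L$ is contractible. So adjunction and duality give
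$$\mathrm{Ext}_G^j(P_\lambda,I)=\mathrm{Ext}^j_{K_L}\big(P_\lambda,\mathbb C_{V_{>m}}[p+u]\big)=H^{j+h}_{K_L}\big(\mathrm{pt},\ \mathbb DR\Gamma_c(V_{>m},P_\lambda)\big).$$

Apply Lemma 5.2 to $J=j_*\tilde{\mathcal K}$ on $V\times\mathbb R$, where $\mathcal K=\mathbb C_{F_\lambda}[n]$. We use the action
$$s\cdot(x,t)=\big(s^{m+1/2}\nu(s)^{-1}x,\ s^{m+1/2}t\big).$$
Since $m\ge0$, we have $E^+=V_{\le m}\times\mathbb R$ and $E^-=V_{>m}$. We obtain $K_L$-equivariant isomorphisms
$$R\Gamma_c(V_{>m},P_\lambda)\cong R\Gamma_{V_{\le m}}(V,\mathcal K)\cong R\Gamma(F_\lambda\cap V_{\le m},\mathbb C)[n-2u].$$

Let $\tilde C=\{\kappa\in K\mid\kappa v\in V_{\le m}\}$. It is a principal $K_L$-bundle over $\mathrm{Hess}_v$. The group $M$ acts freely on it and preserves its orientation. So $C=\tilde C/M$ is a closed oriented manifold of real dimension $2h+\dim L=n-2u$.

We have $G=G_\le\times_{K_L}K$, and $G_\le$ retracts equivariantly onto $K_L$. Hence $F_\lambda\cap V_{\le m}$ retracts $K_L$-equivariantly onto $C$. By Poincaré duality,
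$$\mathbb DR\Gamma_c(V_{>m},P_\lambda)\cong R\Gamma(C,\mathbb C).$$
Finally, $H^*_{K_L}(C)=H^*(\mathrm{Hess}_v)^M$. $\Box$

*Proof of Theorem 5.1.* By the decomposition theorem ([BBD], [BL]),
$$I=\bigoplus_i T_i\otimes W_i,$$
where the $T_i$ are distinct simple perverse sheaves and the $W_i$ are nonzero graded vector spaces. By the relative hard Lefschetz theorem, the Poincaré polynomial $w_i$ of $W_i$ satisfies $w_i(z)=w_i(z^{-1})$. For general $\lambda$, put
$$e_i(z)=\sum_{j\ge0}\dim\mathrm{Ext}_G^j(P_\lambda,T_i)\,z^j.$$

By Lemma 5.3 and Poincaré duality on $\mathrm{Hess}_v$, the sum $\sum_iw_ie_i$ is a Laurent polynomial invariant under $z\mapsto z^{-1}$. Differentiating at $z=1$ gives $\sum_iw_i(1)e_i'(1)=0$. All the terms are nonnegative, so each $e_i$ is constant. Lemma 5.3 now gives
$$\sum_i\dim W_i\cdot\mathrm{rank}\,\mathcal R(T_i)=\dim H^*(\mathrm{Hess}_v)^{G_v}.$$

The subspaces $V_{>m}$ and $V_{\le m}$ are orthogonal complements. So they define complementary orthogonal subbundles of the trivial bundle over $K/K_L$. Hence $\mathcal FI=\pi'_*\mathbb C[d+h]$. Taking sections over a general orbit, we get an isomorphism of local systems
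$$H^{*+h}(\mathrm{Hess}_v)^{G_v}\cong\bigoplus_i\mathcal M(T_i)\otimes W_i.$$
Comparing ranks shows that every inclusion $\mathcal R(T_i)\subset\mathcal M(T_i)$ is an equality. By Theorem 3.1(iv), each nonzero $\mathcal M(T_i)$ is a Springer representation. $\Box$

**Example 5.4. Projective Hypersurfaces.** Let $SL_N$ act on the forms of degree $a$ in $N$ variables, with $N\ge4$ and $a\ge3$. The general orbit is closed, and its stabilizer is central [MM]. Fix $0<b<N$. Let $\nu$ have weight $N-b$ on $b$ of the variables and weight $-b$ on the others. Take $m=a(N-b)-1$.

Then $\mathrm{Hess}_v$ is the variety of $(b-1)$-planes on the hypersurface $v=0$, and the stabilizer acts trivially on it. For $b=1$, we find that the monodromy representation on the cohomology of a smooth hypersurface is a sum of Springer representations. For $(N,a,b)=(4,3,2)$, the same holds for the permutation representation on the 27 lines of a cubic surface.
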